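\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Th}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cE}{\mathcal{E}}

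\title[Asymptotics of homotopy groups at large primes]{Asymptotic structure of the homotopy groups of finite complexes at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a simply-connected finite complex whose mod $p$ loop space homology has exponential growth rate $\alpha$. In this paper we show that, for every prime $p$ outside an explicit finite set, the $p$-local homotopy groups of $X$ agree with the stable homotopy groups of a wedge of spheres and Moore spaces, up to an error with at most $e^{(\alpha/p+o(1))n}$ generators in degree $n$. This gives an asymptotic formula for the number of cyclic summands of each order $p^r$. It also proves, at all but finitely many primes, the conjecture of Huang and Theriault that every rationally hyperbolic finite complex is $\Z/p^r$-hyperbolic for all $r$. The last section applies these results to polyhedral products.
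\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a simply-connected finite complex. By a theorem of Serre, $X$ is either contractible or has infinitely many non-trivial homotopy groups. McGibbon and Neisendorfer \cite{MN} showed that infinitely many of them contain $p$-torsion as soon as $\widetilde H_*(X;\F_p)\ne0$. Iriye, Kishimoto and Levi \cite{IKL} determined which polyhedral products have a finite Postnikov decomposition, even in a generalised sense, and which are rationally elliptic. Outside such exceptional cases, one would like to know what the infinitely many homotopy groups look like.

Their ranks are well understood. For a sequence $(b_n)$ of non-negative integers, define the \emph{growth rate} by
\[
\gr(b_n)=\limsup_{n\to\infty}\frac1n\log(1+b_0+\cdots+b_n).
\]
Put $d=\dim X$ and $\alpha_0=\gr(\rank\pi_n(X))$. F\'elix, Halperin and Thomas \cite{FHT} proved that either $\pi_*(X)\otimes\Q$ is finite dimensional, or $0<\alpha_0<\infty$ and
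\begin{equation}\label{FHT}
\sum_{i=n+2}^{n+d}\rank\pi_i(X)=e^{(\alpha_0+o(1))n}.
\end{equation}
In the first case $X$ is called \emph{rationally elliptic}, and in the second \emph{rationally hyperbolic}.

The torsion is much harder to describe. Let $c_r(G)$ denote the number of summands $\Z/p^r$ in a cyclic decomposition of a finitely generated abelian group or $\Z_{(p)}$-module $G$. Following Huang and Wu \cite{HW}, call $X$ \emph{$\Z/p^r$-hyperbolic} if
\[
\liminf_{n\to\infty}\frac1n\log\sum_{i\le n}c_r(\pi_i(X))>0.
\]
Huang and Theriault \cite[Conjecture 1.6]{HT} conjectured that a rationally hyperbolic finite complex is $\Z/p^r$-hyperbolic for all $p$ and all $r\ge1$. This is a strong quantitative form of the hyperbolic direction of Moore's conjecture. Exponential lower bounds for torsion have been obtained for various suspensions \cite{HW,Bo1,Bo2,BH}, for complexes with an inert attaching map \cite{HT,Hu}, and, at large primes, for skeleta of Poincar\'e duality complexes \cite{BCHST}. Related results for polyhedral products appear in \cite{HST,El}. All of them use some special structure of the space.

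In this paper, we consider an arbitrary $X$, and compute its $p$-local homotopy groups at large primes in terms of the stable stems, up to an exponentially smaller error. We first specify the primes to which this applies.

\begin{definition}
An odd prime $p$ is \emph{admissible} for $X$ if $2p\ge\dim X+3$ and $H_2(X;\Z)$ has no $p$-torsion.
\end{definition}

Put $\alpha_p=\gr(\dim H_n(\Omega X;\F_p))$. Let $(E_s,\beta_s)_{s\ge1}$ be the Bockstein spectral sequence of $H^*(\Omega X;\F_p)$, and let $QE_s$ be the module of indecomposables of $E_s$. Define
\[
w_m=\rank\pi_{m+1}(X),\qquad w_{m,s}=\rank(\beta_s\colon Q^mE_s\to Q^{m+1}E_s).
\]
Let $W_X$ be the $p$-local wedge of $w_m$ spheres $S^m$ and $w_{m,s}$ Moore spaces $S^m\cup_{p^s}e^{m+1}$, for all $m\ge3$ and $s\ge1$. Our main theorem is the following.

\begin{Th}\label{main}
Let $X$ be a simply-connected finite complex, and let $p$ be admissible for $X$. Then there is a stable map $\Omega X\to W_X$ such that the kernel and the cokernel of the induced homomorphism
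\[
\pi_{n+1}(X)_{(p)}\cong\pi_n(\Omega X)_{(p)}\longrightarrow\pi_n^s(W_X)
\]
are generated by at most $e^{(\alpha_p/p+o(1))n}$ elements.
\end{Th}

Both sides have growth rate $\alpha_p$, so the error is at most about the $p$-th root of the main term. An error of this size is to be expected, because the $p$-local homotopy groups of an odd sphere $S^m$ are stable only up to degree about $pm$. Anick \cite{An} proposed that, at large primes, $\Omega X$ should be a product of spheres, looped spheres and factors of looped Moore spaces. Theorem \ref{main} gives the leading term that such a decomposition would predict, without assuming or producing a decomposition.

The error is small enough to count the summands of each order separately. Let $\SSS$ denote the $p$-local sphere spectrum.

\begin{Th}\label{formula}
Let $X$ and $p$ be as in Theorem \ref{main}, and let $\epsilon>0$. Then, uniformly in $r\ge1$,
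\[
c_r(\pi_{n+1}X)=\sum_{m\ge3}\Bigl(w_m\,c_r(\pi_{n-m}\SSS)+\sum_{s\ge r}w_{m,s}\,c_r(\pi_{n-m}(\SSS/p^s))\Bigr)+O\bigl(e^{(\alpha_p/p+\epsilon)n}\bigr).
\]
The growth rates of $c_r(\pi_nX)$ and $\dim E_r^n$ are equal whenever one of them exceeds $\alpha_p/p$. In particular, $\gr(c_1(\pi_nX))=\alpha_p$.
\end{Th}

Combining this with \eqref{FHT} settles the Huang--Theriault conjecture at almost all primes. The conclusion holds in every interval of $\dim X$ consecutive degrees, and at the full rational rate.

\begin{Th}\label{hyperbolic}
Let $X$ be a rationally hyperbolic simply-connected finite complex of dimension $d$ with $c$ cells. Let $p$ be an admissible prime with $p>(\log c)/\alpha_0$. Then for every $r\ge1$,
\[
\sum_{i=n+1}^{n+d}c_r(\pi_i(X))\ge e^{(\alpha_0-o(1))n}.
\]
Hence, for all but finitely many primes $p$, the complex $X$ is $\Z/p^r$-hyperbolic for all $r\ge1$.
\end{Th}

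The conjecture is made for all primes, and we do not prove it at the finitely many primes excluded here.

Let $K$ be a simplicial complex, and let $Z_K(X,A)$ be the polyhedral product of a pair $(X,A)$ over $K$. Theorem \ref{hyperbolic} gives a counterpart for torsion of the rational characterisation in \cite{HST,IKL}.

\begin{Th}\label{application}
Let $(X,A)$ be a finite CW-pair with $X$ and $A$ simply-connected, and let $F$ be the homotopy fibre of $A\to X$. Then $Z_K(X,A)$ is $\Z/p^r$-hyperbolic for almost all primes $p$ and all $r\ge1$ if and only if one of the following holds:
\begin{enumerate}
\item $X$ is rationally hyperbolic;
\item $\dim\widetilde H_*(F;\Q)\ge2$ and $K$ is not a simplex;
\item $\dim\widetilde H_*(F;\Q)=1$ and two distinct minimal non-faces of $K$ intersect.
\end{enumerate}
\end{Th}

The proof of Theorem \ref{main} rests on one observation. In characteristic $p$, passing to the indecomposables of a differential Hopf algebra fails to commute with homology only through elements whose degree is at least $p$ times that of their source. When the algebra grows exponentially, there are few such elements, even if they are counted over all pages of a spectral sequence. The methods here go back to Browder \cite{Br1,Br2} and to Moore and Smith \cite{MS}.

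In Section \ref{Negligible} we make this observation precise. In Section \ref{Loop} we deduce a Whitehead theorem with an error term for maps from loop spaces. In Section \ref{OmegaX} we construct a map from $\Omega X$ to which it applies. Theorems \ref{main}, \ref{formula} and \ref{hyperbolic} are proved in Section \ref{Main}, and Theorem \ref{application} in Section \ref{Polyhedral}.

\section{The class of negligible modules}\label{Negligible}

From now on $p$ is an odd prime, spaces and spectra are localised at $p$, and (co)homology has coefficients in $\F_p$ unless stated otherwise. Graded modules are bounded below and finitely generated over $\Z_{(p)}$ in each degree. We write $\mu(G)$ for the minimal number of generators of $G$, and put $\gr(V)=\gr(\mu(V_n))$ for a graded module $V$. Thus $\gr(V)\le\beta$ if and only if $\sum\mu(V_n)t^n$ converges for $0<t<e^{-\beta}$.

Fix a real number $\alpha\ge0$.

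\begin{definition}
A graded module $V$ is \emph{negligible} if $\gr(V)\le\alpha/p$. A homomorphism of graded modules is a \emph{near-isomorphism} if its kernel and cokernel are negligible.
\end{definition}

Negligible modules are closed under shifts, submodules, quotients and extensions. Hence near-isomorphisms have the two-out-of-three property. If $\gr(V)\le\alpha$, then any module with $O(\sum_{j\le n/p+1}\mu(V_j))$ generators in degree $n$ is negligible.

\begin{lemma}\label{elementary}
\begin{enumerate}
\item $\gr(V\otimes V')\le\max\{\gr(V),\gr(V')\}$.
\item If $V$ is a positively graded vector space, then the free graded commutative algebra on $V$ has growth rate $\gr(V)$.
\item If the kernel and the cokernel of a homomorphism $G\to G'$ of finitely generated $\Z_{(p)}$-modules are each generated by $e$ elements, then $|c_r(G)-c_r(G')|\le2e$ for all $r$.
\end{enumerate}
\end{lemma}

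\begin{proof}
The first statement is clear. The second holds because, for $0<t<1$, the product $\prod(1-t^n)^{-v_n}$ converges exactly when $\sum v_nt^n$ does. For the third, the kernel and the cokernel of $p^iG\to p^iG'$ are again generated by $e$ elements, so $|\mu(p^iG)-\mu(p^iG')|\le e$. Now use $c_r(G)=\mu(p^{r-1}G)-\mu(p^rG)$.
\end{proof}

We shall use that the Steenrod algebra $\mathcal A$ and the stable stems $\pi_*\SSS$ have growth rate $0$. For the stable stems this follows from the May spectral sequence; see \cite{Bu}. Counting cells in a minimal cell structure, we obtain for every simply-connected space $Z$ of finite type
\begin{equation}\label{cells}
\mu(\pi_n^s(Z))\le\sum_{m\le n}\dim\widetilde H_m(Z)\cdot\mu(\pi_{n-m}\SSS).
\end{equation}

By a \emph{Hopf algebra} we mean a connected, graded commutative Hopf algebra $E$ of finite type over $\F_p$. We write $PE$ and $QE$ for its primitives and indecomposables. The following is contained in \cite[Propositions 4.21 and 4.23]{MM}.

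\begin{lemma}\label{PQ}
The kernel of $P^nE\to Q^nE$ has dimension at most $\dim E^{n/p}$, where $E^{n/p}=0$ if $p\nmid n$. If $E$ is cocommutative, then the same bound holds for the cokernel.
\end{lemma}

By Borel's theorem \cite[Theorem 7.11]{MM}, the algebra $E$ is a tensor product of monogenic algebras. Their generators $x_i$ are exterior if $|x_i|$ is odd. If $|x_i|$ is even, they are polynomial or truncated at a height which is a power of $p$. Call the non-zero elements $x_i^{p^j}$, $j\ge0$, the \emph{simple generators} of $E$, and let $g^n(E)$ be their number in degree $n$. The Poincar\'e series of $E$ is
\[
\prod_{n\text{ odd}}(1+t^n)^{g^n(E)}\prod_{n\text{ even}}(1+t^n+\cdots+t^{(p-1)n})^{g^n(E)},
\]
so it determines the numbers $g^n(E)$. Put $\phi^n(E)=g^n(E)-\dim Q^nE$. This counts the simple generators of degree $n$ with $j\ge1$, and therefore
\begin{equation}\label{phi}
0\le\phi^n(E)\le\dim E^{n/p}.
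\end{equation}

Let $d$ be a differential of degree $1$ on $E$ which is a derivation and a coderivation. Then $HE$ is a Hopf algebra, and there is a natural map
\[
\lambda\colon Q(HE)\to H(QE).
\]

\begin{proposition}\label{Hopf}
For every $n$,
\[
\dim\Ker\lambda^n+\dim\Coker\lambda^{n-1}\le\phi^n(E)-\phi^n(HE)+\sum_{j\le n/p}\rank(d|_{E^j}).
\]
\end{proposition}

\begin{proof}
For a positively graded vector space $G$, let $T(G)$ be the free graded commutative algebra on $G$ modulo the $p$-th powers of elements of $G$, with $G$ primitive. Then $PT(G)=G$.

We first filter $E$. The monomials in the simple generators, with exponents less than $p$ for even generators and less than $2$ for odd ones, form a basis of $E$. Give $x_i^{p^j}$ the weight $(p+1)^j$, extend weights additively to this basis, and let $F^w$ be the span of the basis elements of weight at least $w$. Then $F^1$ is the augmentation ideal, and $F^2$ is its square.

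The $p$-th power of a simple generator $y$ is either zero or a simple generator of weight greater than $p$ times that of $y$. So the filtration is multiplicative, and $p$-th powers carry $F^w$ into $F^{(p+1)w}$. The reduced coproduct of $x_i$ lies in $F^2(E\otimes E)$, so that of a simple generator of weight $w$ lies in $F^{2w}(E\otimes E)$. Finally, $dx_i\in F^1$, and $d$ kills $p$-th powers. Thus the filtration gives a spectral sequence $(\cE_i,d_i)_{i\ge0}$ of Hopf algebras converging to $HE$, in which $d_i$ raises weight by $i$. Its first page is $\cE_0=T(G_0)$, where $G_0$ has the simple generators as a basis.

Suppose that $\cE_i=T(G_i)$. The differential preserves the primitives $G_i$. Write $G_i$ as the direct sum of $H(G_i)$ and of acyclic complexes with homogeneous bases $\{x,y=d_ix\}$. The reduced homology of $T(\langle x,y\rangle)$ is one dimensional. It is spanned by $x^{p-1}y$ if $|x|$ is even, and by $xy^{p-1}$ if $|x|$ is odd. In both cases this class is primitive, of odd degree greater than $p|x|$, and of weight at least $p$. By the K\"unneth theorem,
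\[
\cE_{i+1}=T(G_{i+1}),\qquad G_{i+1}=H(G_i)\oplus N_i,
\]
where $N_i$ has one such basis element for each pair $\{x,y\}$. Since $\sum_i\rank(d_i|_{\cE_i^j})=\rank(d|_{E^j})$, we have
\[
\sum_i\dim N_i^n\le\sum_{j\le n/p}\rank(d|_{E^j}).
\]

The weight one parts of $G_0$, $G_1$ and $G_\infty$ are $QE$, $H(QE)$ and $\Ima\lambda$, respectively. Let $G_i^+$ be the part of $G_i$ of weight at least two. In degree $n$, the space $G_0^+$ has dimension $\phi^n(E)$. The differentials $d_i$, $i\ge1$, which leave weight one and degree $n-1$ have total rank $\dim\Coker\lambda^{n-1}$, and they land in $G_i^+$. Hence
\[
\dim(G_\infty^+)^n\le\phi^n(E)+\sum_i\dim N_i^n-\dim\Coker\lambda^{n-1}.
\]
On the other hand, $HE$ and $T(G_\infty)$ have the same Poincar\'e series, so
\[
\dim G_\infty^n=g^n(HE)=\dim\Ima\lambda^n+\dim\Ker\lambda^n+\phi^n(HE).
\]
Therefore $\dim(G_\infty^+)^n=\dim\Ker\lambda^n+\phi^n(HE)$, and the inequality follows.
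\end{proof}

The right hand side of Proposition \ref{Hopf} can be summed over the pages of a spectral sequence.

\begin{corollary}\label{SS}
Let $(E_r,d_r)_{r\ge r_0}$ be a spectral sequence of Hopf algebras, with differentials of total degree $1$, and let $\lambda_r\colon QE_{r+1}\to H(QE_r)$ be the natural maps. Then
\[
\sum_{r\ge r_0}\bigl(\dim\Ker\lambda_r^n+\dim\Coker\lambda_r^{n-1}\bigr)\le2\sum_{j\le n/p}\dim E_{r_0}^j.
\]
In particular, if $\gr(E_{r_0})\le\alpha$, then $\bigoplus_r\Ker\lambda_r$ and $\bigoplus_r\Coker\lambda_r$ are negligible.
\end{corollary}

\begin{proof}
The terms $\phi^n(E_r)-\phi^n(E_{r+1})$ telescope, and by \eqref{phi} their sum is at most $\dim E_{r_0}^{n/p}$. Also $\sum_r\rank(d_r|_{E_r^j})\le\dim E_{r_0}^j$.
\end{proof}

\section{Basic properties of loop spaces}\label{Loop}

In this section we show that a map out of a loop space which is a near-isomorphism on indecomposables is a near-isomorphism on homotopy groups. All spaces are of finite type over $\Z_{(p)}$.

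Let $E$ be a Hopf algebra with $E^1=0$, and with Borel generators $x_i$. Recall that $\Tor^E(\F_p,\F_p)$ is a tensor product of exterior and divided power algebras, with the factor
\begin{equation}\label{Tor}
\Gamma[sx],\qquad\Lambda(sx),\qquad\text{or}\qquad\Lambda(sx)\otimes\Gamma[tx]
\end{equation}
for each generator $x$ which is exterior, polynomial, or truncated at height $h$, respectively. Here $sx\in\Tor_1$ has total degree $|x|-1$, and $tx\in\Tor_2$ has total degree $h|x|-2$. By Lemma \ref{elementary}, the growth rate of $\Tor^E(\F_p,\F_p)$ is at most $\gr(QE)$.

The next lemma is a quantitative form of the suspension theorems of Browder \cite{Br2} and Clark \cite{Cl}.

\begin{lemma}\label{suspension}
Let $Y$ be a simply-connected loop space with $\gr(H^*(Y))\le\alpha$. Then $\gr(H^*(\Omega Y))\le\alpha$, and the cohomology suspension
\[
\sigma^*\colon Q^{*+1}H^*(Y)\to P^*H^*(\Omega Y)
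\]
is a near-isomorphism.
\end{lemma}

\begin{proof}
The Eilenberg--Moore spectral sequence $E_2=\Tor^{H^*(Y)}(\F_p,\F_p)\Rightarrow H^*(\Omega Y)$ is a spectral sequence of Hopf algebras \cite{Sm}. We have $\gr(E_2)\le\alpha$, which gives the first claim. The map $\sigma^*$ is the edge homomorphism
\[
QH^*(Y)=E_2^{-1,*}\to E_\infty^{-1,*}\subset H^*(\Omega Y).
\]
Column $0$ is $\F_p$, so column $-1$ contains no non-zero decomposables. Write $QE_r=E_r^{-1,*}\oplus M_r$, where $M_r$ is the sum of the remaining columns.

By \eqref{Tor}, $M_2$ has a basis consisting of the elements $\gamma_{p^i}(sx)$ with $x$ exterior and $i\ge1$, and $\gamma_{p^i}(tx)$ with $x$ truncated and $i\ge0$. A given $x$ contributes at most one element in each degree, and only in degrees at least $p(|x|-1)$. So $M_2$ is negligible. Since $\lambda_r$ preserves columns,
\[
\dim M_{r+1}^n\le\dim M_r^n+\dim\Ker\lambda_r^n.
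\]
By Corollary \ref{SS}, the dimensions of all the $M_r$, including $M_\infty$, are bounded by those of a single negligible module.

A differential into column $-1$ vanishes on decomposables, so it factors through $M_r$. At most $n$ differentials hit that column in total degree $n$. Hence $\Ker\sigma^*$ is negligible.

The algebra $H^*(\Omega Y)$ is generated by $\Ima\sigma^*$ together with lifts of a basis of $M_\infty$. So $\Ima\sigma^*$ maps onto a subspace of $QH^*(\Omega Y)$ with negligible quotient. By Lemma \ref{PQ}, the kernel of $PH^*(\Omega Y)\to QH^*(\Omega Y)$ is negligible. Hence so is $\Coker\sigma^*$.
\end{proof}

\begin{lemma}\label{fibre}
Let $g\colon Y'\to Y''$ be a loop map of connected, homotopy commutative loop spaces whose cohomology has growth rate at most $\alpha$. Suppose that $Y''$ is simply-connected, and that $g^*\colon PH^*(Y'')\to PH^*(Y')$ is a near-isomorphism. Then the homotopy fibre of $g$ has negligible cohomology.
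\end{lemma}

\begin{proof}
Put $R=H^*(Y'')$ and $S=H^*(Y')$. Let $B$, $J$ and $C$ be the kernel, image and cokernel of $g^*\colon R\to S$ in the abelian category of bicommutative Hopf algebras. Then $R$ is free over $B$ with $R\otimes_B\F_p=J$, and $S\cong J\otimes C$ as a $J$-module \cite[Theorem 4.4]{MM}. As in \cite{MS}, change of rings gives an additive isomorphism
\[
\Tor^R(S,\F_p)\cong C\otimes\Tor^B(\F_p,\F_p).
\]
By Lemma \ref{PQ}, the map $QR\to QS$ is a near-isomorphism, so its cokernel $QC$ is negligible. The module $PB=\Ker(PR\to PS)$ is negligible, and hence so is $QB$, again by Lemma \ref{PQ}. Since $B^1=0$, both tensor factors above are negligible by Lemma \ref{elementary} and \eqref{Tor}. The result follows from the Eilenberg--Moore spectral sequence.
\end{proof}

The comparison between the growth of homotopy groups and that of loop space homology is due to Henn \cite{He} and Iriye \cite{Ir}. We prove the form that we need.

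\begin{lemma}\label{homotopy}
Let $Z$ be a connected loop space with $\gr(\pi_*(Z))<\infty$. Then $\gr(\pi_*(Z))\le\gr(H^*(Z))$.
\end{lemma}

\begin{proof}
As a space, $Z$ is the product of localised circles and a covering space $Z'$ whose fundamental group is a finite $p$-group $\pi$. The module $\F_p[\pi]$ has a filtration with trivial quotients, so the $n$-th Betti number of the universal cover of $Z$ is at most $|\pi|\dim H_n(Z')$. We may therefore assume that $Z$ is simply-connected.

Put $\beta=\gr(H^*(Z))$ and $\gamma=\gr(\pi_*(Z))$, and suppose that $\gamma>\beta$. Let $Z_j$ be the $j$-connected cover of $Z$, so that $Z_1=Z$. For $j\ge2$ there is a fibration of loop spaces
\[
K_j\to Z_j\to Z_{j-1},\qquad K_j=K(\pi_j(Z),j-1).
\]
The algebra $H^*(K_j)$ is generated by Steenrod operations on at most $2\mu(\pi_jZ)$ classes of degrees $j-1$ and $j$. By Lemma \ref{elementary}, the algebra
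\[
\mathcal H=H^*(Z)\otimes\bigotimes_{j\ge2}H^*(K_j)
\]
has growth rate at most $\gamma$. By induction on $j$, the dimensions of the $E_2$-term of the Serre spectral sequence of each of these fibrations are bounded by those of $\mathcal H$.

These are spectral sequences of Hopf algebras \cite{Br2}, and lifts of generators of $E_\infty$ generate $H^*(Z_j)$. So Corollary \ref{SS} gives
\[
\dim Q^mH^*(Z_j)\le\dim Q^mH^*(Z_{j-1})+\dim Q^mH^*(K_j)+2\dim\mathcal H^{\le m/p}.
\]
Let $n\ge2$ and $k=\lceil n/2\rceil$. In positive degrees $m\le n$, the algebra $H^*(Z_k)$ has no decomposables. Summing over $j\le k$, we obtain for these $m$
\[
\dim H^m(Z_k)\le\dim H^m(Z)+2\dim\mathcal A^{\le n}\sum_{j\le k}\mu(\pi_jZ)+2k\dim\mathcal H^{\le n/p}.
\]
The Freudenthal theorem gives $\pi_n(Z)\cong\pi_n^s(Z_k)$. By \eqref{cells}, it follows that $\gamma\le\max\{\beta,\gamma/2,\gamma/p\}$. This contradicts $\beta<\gamma<\infty$.
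\end{proof}

\begin{proposition}\label{Whitehead}
Let $Y$ be a simply-connected loop space with $\gr(H^*(Y))\le\alpha$ and $\gr(\pi_*(Y))<\infty$. Let $W$ be a wedge of $2$-connected spheres and Moore spaces, and let $h\colon\Sigma^\infty Y\to\Sigma^\infty W$ be a map. If
\[
\widetilde H^*(W)\xrightarrow{h^*}\widetilde H^*(Y)\to QH^*(Y)
\]
is a near-isomorphism, then so is the induced map $\pi_*(Y)\to\pi_*^s(W)$.
\end{proposition}

\begin{proof}
The hypothesis implies that $\gr(H^*(W))\le\alpha$. Write $W=\Sigma W'$ with $W'$ simply-connected, and put $Y''=\Omega^\infty\Sigma^\infty W'$. Let $f\colon Y\to\Omega^\infty\Sigma^\infty W$ be the adjoint of $h$, and let $g=\Omega f\colon\Omega Y\to Y''$. The map $f$ need not be an H-map, but $g$ is a loop map.

The algebra $H_*(Y'')$ is free graded commutative on a basis $\{x\}$ of $\widetilde H_*(W')$ and on certain iterated Dyer--Lashof operations $Q^Ix$ with $I$ non-empty \cite[I.4]{CLM}. Each operation takes degree $m$ to degree at least $pm-1$. So in degree $n$ only classes $x$ with $|x|\le(n+1)/p$ contribute to the elements $Q^Ix$, and each contributes at most $(2n+2)^{1+\log_2n}$ of them. Thus these elements span a negligible module, and $\gr(H^*(Y''))\le\alpha$. Dually, the evaluation map $\Sigma^\infty Y''\to\Sigma^\infty W'$ induces a near-isomorphism $\widetilde H^*(W')\to PH^*(Y'')$.

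By naturality, the composite of this map with $g^*$ is
\[
\widetilde H^*(W')\cong\widetilde H^{*+1}(W)\to Q^{*+1}H^*(Y)\xrightarrow{\sigma^*}P^*H^*(\Omega Y).
\]
It is a near-isomorphism by Lemma \ref{suspension}. Hence $g^*$ is a near-isomorphism on primitives. By Lemma \ref{fibre}, the homotopy fibre $Z$ of $g$ has negligible cohomology.

The space $Z$ is a connected loop space. Its homotopy groups have finite growth rate, by \eqref{cells} and the long exact sequence of $g$. So they are negligible by Lemma \ref{homotopy}, and the long exact sequence gives the result.
\end{proof}

\section{Properties of $\Omega X$}\label{OmegaX}

In this section $X$ is a simply-connected finite complex, $p$ is admissible for $X$, and $\alpha=\alpha_p$. We construct a map satisfying the hypothesis of Proposition \ref{Whitehead}.

\subsection{Stable representation of cohomology classes}

The following auxiliary statement is the only place where the dimension of $X$ is used.

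\begin{lemma}\label{splitting}
The spectrum $\Sigma^\infty\Omega X_+$ is a wedge of Moore spectra.
\end{lemma}

\begin{proof}
We work in the $\infty$-category of $p$-local spectra, and write $H=H\Z_{(p)}$. Let $M_s$ be a Moore spectrum with cells in dimensions $s$ and $s+1$, whose homology is $H_s(\Omega X;\Z_{(p)})$ in degree $s$. Consider the tower of spectra
\[
N^\bullet=(\cdots\to N^1\to N^0),\qquad N^t=\bigvee_{s\ge t}M_s.
\]
The $H$-module $C=H\wedge\Omega X_+$ is the sum of its shifted homology groups. So there is an equivalence of towers of $H$-modules $H\wedge N^\bullet\simeq\tau_{\ge\bullet}C$. We choose it so that $M_0=\SSS$ corresponds to the constant loop.

The chains on the fibres of the path fibration form a local system on $X$ with fibre $C$. Truncation is functorial, so this gives a pointed map
\[
\rho\colon X\to B\Aut_H(\tau_{\ge\bullet}C).
\]
We claim that $\rho$ lifts to $B\Aut(N^\bullet)$.

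The tower $N^\bullet$ is the sum of the free towers generated by $M_s$ in position $s$. Hence the map from the endomorphism spectrum of $N^\bullet$ to the spectrum of $H$-linear endomorphisms of $H\wedge N^\bullet$ is
\[
\prod_s\operatorname{map}(M_s,N^s)\to\prod_s\operatorname{map}(M_s,H\wedge N^s).
\]
Its fibre is $\prod_s\operatorname{map}(M_s,I\wedge N^s)$, where $I$ is the fibre of $\SSS\to H$. The homotopy of $I$ begins in degree $2p-3$, the homotopy of $N^s$ is concentrated in degrees at least $s$, and $\dim M_s\le s+1$. So the homotopy of the fibre is concentrated in degrees at least $2p-4>0$. It follows that
\[
B\Aut(N^\bullet)\to B\Aut_H(\tau_{\ge\bullet}C)
\]
is $(2p-3)$-connected. Since $\dim X\le2p-3$, a pointed lift of $\rho$ exists.

Looping the lift gives an action of $\Omega X$ on $N^0$, which becomes the translation action on $C$ after smashing with $H$. The orbit map of $M_0\to N^0$ is therefore a map $\Sigma^\infty\Omega X_+\to N^0$ inducing an isomorphism on homology. It is an equivalence, as both spectra are connective.
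\end{proof}

Let $Y$ be the universal cover of $\Omega X$. It is a simply-connected loop space. The module $\pi_1(\Omega X)=H_2(X;\Z_{(p)})$ is free, so
\begin{equation}\label{torus}
\Omega X\simeq Y\times S^1\times\cdots\times S^1.
\end{equation}
Thus $\gr(H^*(Y))=\alpha$. Moreover, the Bockstein spectral sequences of $Y$ and $\Omega X$ differ only by an exterior algebra on permanent cycles of degree one. This changes neither the numbers $w_{m,s}$ nor the growth rates of the pages, and from now on $E_s$ denotes the spectral sequence of $Y$.

\begin{corollary}\label{represent}
Every class in $\widetilde H^m(Y;\Z/p^s)$ is the pullback of the fundamental class under a map $\Sigma^\infty Y\to\Sigma^m\SSS/p^s$. Every class in $\widetilde H^m(Y;\Z_{(p)})$ is the pullback of the fundamental class under a map $\Sigma^\infty Y\to\Sigma^m\SSS$.
\end{corollary}

\begin{proof}
By \eqref{torus} and Lemma \ref{splitting}, it suffices to prove this for each $M_j$ in place of $\Sigma^\infty Y$. If $j>m$, the class is zero. If $j\le m$, then $\dim M_j\le m+1$, while the fundamental classes are $(m+2p-3)$-connected maps to Eilenberg--MacLane spectra. So the class lifts.
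\end{proof}

\subsection{Choice of the wedge summands}

\begin{proposition}\label{choice}
There are a wedge $W$ of simply-connected spheres and Moore spaces, and a map $h\colon\Sigma^\infty Y\to\Sigma^\infty W$, with the following properties:
\begin{enumerate}
\item $W$ has $\dim Q^mE_\infty$ summands $S^m$ and $w_{m,s}$ summands $S^m\cup_{p^s}e^{m+1}$;
\item if $V_s$ is the $s$-th page of the reduced Bockstein spectral sequence of $W$, then the map $h_s\colon V_s\to QE_s$ induced by $h$ is a near-isomorphism for every $s\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every element of $E_s$ is represented by a class with coefficients in $\Z/p^s$. For each $s$, choose homogeneous classes $u_i\in H^*(Y;\Z/p^s)$ such that the elements $\beta_su_i$ form a basis of $\beta_s(QE_s)$. Choose also homogeneous classes in $H^*(Y;\Z_{(p)})$ which give a basis of $QE_\infty$. There are finitely many classes in each degree. So the maps provided by Corollary \ref{represent} assemble to a map $h$ into a wedge $W$ as in (1).

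As a complex, $V_s=A_s\oplus V_{s+1}$, where $A_s$ is the acyclic complex coming from the mod $p^s$ Moore spaces and $V_{s+1}$ has zero differential. By construction, $h_s$ maps $A_s$ isomorphically onto an acyclic subcomplex of $QE_s$ containing all boundaries. The quotient of $QE_s$ by this subcomplex is $H(QE_s)$. Hence the kernel and the cokernel of $h_s$ are isomorphic to those of the composite
\[
V_{s+1}\xrightarrow{h_{s+1}}QE_{s+1}\xrightarrow{\lambda_s}H(QE_s).
\]
In a fixed degree $n$, the map $h_s$ is an isomorphism for all large $s$. Downward induction gives
\[
\dim\Ker h_s^n\le\sum_{r\ge s}\dim\Ker\lambda_r^n,\qquad\dim\Coker h_s^n\le\sum_{r\ge s}\dim\Coker\lambda_r^n.
\]
The Bockstein spectral sequence of $Y$ is a spectral sequence of Hopf algebras \cite{Br1}, so (2) follows from Corollary \ref{SS}.
\end{proof}

\section{Proofs of the main theorems}\label{Main}

We keep the notation of Section \ref{OmegaX}. In the language of Section \ref{Negligible}, Theorem \ref{main} reads as follows.

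\begin{theorem}\label{main rephrase}
There is a map $\Sigma^\infty\Omega X\to\Sigma^\infty W_X$ inducing a near-isomorphism $\pi_*(\Omega X)\to\pi_*^s(W_X)$.
\end{theorem}

\begin{proof}
Take $h$ and $W$ from Proposition \ref{choice}, and collapse the finitely many summands of $W$ with bottom cell in dimension two. The map $\widetilde H^*(W)\to QH^*(Y)$ remains a near-isomorphism. By a theorem of Henn \cite{He}, the number of generators of $\pi_n(X)$ grows at most exponentially. So Proposition \ref{Whitehead} shows that $\pi_*(Y)\to\pi_*^s(W)$ is a near-isomorphism.

It remains to adjust the number of spheres. The algebra $E_\infty$ is the mod $p$ reduction of $H^*(Y;\Z_{(p)})$ modulo torsion. Hence, for $m\ge3$,
\[
\dim Q^mE_\infty\ge\dim Q^mH^*(Y;\Q)=\rank\pi_m(Y)=w_m.
\]
Comparing ranks in the near-isomorphism above shows that the difference $\dim Q^mE_\infty-w_m$ has growth rate at most $\alpha/p$. Collapsing the surplus spheres gives a map $W\to W_X$, which is a near-isomorphism on stable homotopy by \eqref{cells}. Finally, precompose with the projection $\Omega X\to Y$ from \eqref{torus}.
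\end{proof}

To produce summands of a prescribed order we use the image of $J$.

\begin{lemma}\label{J}
Let $r\ge1$ and $k=2(p-1)p^{r-1}-1$. Then $\pi_k\SSS$ and $\pi_k(\SSS/p^s)$, for $s\ge r$, have a direct summand $\Z/p^r$. If $s<r$, then $\pi_*(\SSS/p^s)$ has no such summand.
\end{lemma}

\begin{proof}
The image of $J$ in $\pi_k\SSS$ is a direct summand $\Z/p^r$ \cite{Ad}. Let $x$ be a generator. Since $p$ is odd, $p^s$ annihilates $\pi_*(\SSS/p^s)$, which proves the last statement.

Let $s\ge r$, and let $\bar x\in\pi_k(\SSS/p^s)$ be the image of $x$. Then $p^r\bar x=0$. The element $p^{r-1}\bar x$ has non-zero image in $\pi_k(\SSS/p^r)$, a group annihilated by $p^r$. So $p^{r-1}\bar x$ is not divisible by $p^r$, and $\bar x$ generates a direct summand $\Z/p^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
The formula follows from Theorem \ref{main rephrase}, Lemma \ref{elementary}(3) and the last statement of Lemma \ref{J}.

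By Lemma \ref{J} and $\gr(\pi_*\SSS)=0$, the main term of the formula has the same growth rate as $w_m+\sum_{s\ge r}w_{m,s}$. This counts the summands of $W_X$ which contribute to the $r$-th page of its Bockstein spectral sequence. That page differs from $V_r$ by a negligible module, and $V_r$ is near-isomorphic to $QE_r$ by Proposition \ref{choice}. Lemma \ref{elementary}(2) gives $\gr(QE_r)=\gr(E_r)$. Therefore
\[
\max\{\gr(c_r(\pi_nX)),\alpha_p/p\}=\max\{\gr(E_r),\alpha_p/p\}.
\]
This is the second statement. The last one follows, since $\gr(E_1)=\alpha_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyperbolic}]
By the Eilenberg--Moore spectral sequence, $H_*(\Omega X)$ is additively a subquotient of a tensor algebra on at most $c$ generators of positive degree. So $\alpha_p\le\log c$, and the hypothesis on $p$ gives $\alpha_p/p<\alpha_0$.

Fix $r$, and let $k$ be as in Lemma \ref{J}. All summands in the main term of Theorem \ref{formula} are non-negative. Keeping only the one with $n-m=k$, we obtain for every $\epsilon>0$
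\[
c_r(\pi_{i+k}(X))\ge\rank\pi_i(X)-O\bigl(e^{(\alpha_p/p+\epsilon)i}\bigr).
\]
Choose $\epsilon<\alpha_0-\alpha_p/p$, sum over $d$ consecutive values of $i$, and apply \eqref{FHT}. This gives the stated inequality. The conditions on $p$ exclude only finitely many primes and do not involve $r$, so the last assertion follows.
\end{proof}

\begin{remark}
The bound on $\dim X$ was used only to prove Lemma \ref{splitting}. So Theorems \ref{main} and \ref{formula} hold at every odd prime for which $H_2(X;\Z)$ has no $p$-torsion and $\Omega X$ is stably a wedge of Moore spectra.
\end{remark}

\section{Polyhedral products}\label{Polyhedral}

In this section spaces are no longer localised. For a simplicial complex $K$ with vertex set $[m]$, recall that
\[
Z_K(X,A)=\bigcup_{\sigma\in K}Y_1^\sigma\times\cdots\times Y_m^\sigma,
\]
where $Y_i^\sigma=X$ for $i\in\sigma$ and $Y_i^\sigma=A$ otherwise. Let $(X,A)$ and $F$ be as in Theorem \ref{application}. Then $Z_K(X,A)$ is a simply-connected finite complex, and $F$ is connected. The following is the simply-connected case of \cite[Theorem 3]{IKL}, applied to the rationalisation of $(X,A)$; see also \cite[Theorem 1.2]{HST}.

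\begin{lemma}\label{elliptic}
The space $Z_K(X,A)$ is rationally elliptic if and only if $X$ is rationally elliptic and one of the following holds: $K$ is a simplex; $\widetilde H_*(F;\Q)=0$; or $\dim\widetilde H_*(F;\Q)=1$ and the minimal non-faces of $K$ are pairwise disjoint.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{application}]
By Lemma \ref{elliptic}, one of the three conditions of the theorem holds exactly when $Z_K(X,A)$ is rationally hyperbolic. In that case Theorem \ref{hyperbolic} applies.

Otherwise $Z_K(X,A)$ is rationally elliptic. McGibbon and Wilkerson \cite{MW} proved that, for almost all primes $p$, the $p$-torsion in the homotopy groups of a rationally elliptic simply-connected finite complex has bounded exponent. For such $p$ and large $r$, there is no summand $\Z/p^r$ at all.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} J.F. Adams, On the groups $J(X)$, IV, \emph{Topology} \textbf{5} (1966), 21--71.

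\bibitem{An} D. Anick, Single loop space decompositions, \emph{Trans. Amer. Math. Soc.} \textbf{334} (1992), 929--940.

\bibitem{BCHST} S. Basu, S. Chenery, R. Huang, L. Stanton, and S. Theriault, Local inertness of Poincar\'e duality complexes, arXiv:2608.17563.

\bibitem{Bo1} G. Boyde, $p$-hyperbolicity of homotopy groups via $K$-theory, arXiv:2101.04591.

\bibitem{Bo2} G. Boyde, $\Z/p^r$-hyperbolicity via homology, arXiv:2106.03516.

\bibitem{BH} G. Boyde and R. Huang, Some asymptotic formulae for torsion in homotopy groups, arXiv:2301.02497.

\bibitem{Br1} W. Browder, Torsion in $H$-spaces, \emph{Ann. of Math.} \textbf{74} (1961), 24--51.

\bibitem{Br2} W. Browder, On differential Hopf algebras, \emph{Trans. Amer. Math. Soc.} \textbf{107} (1963), 153--176.

\bibitem{Bu} R. Burklund, How big are the stable homotopy groups of spheres?, with an appendix joint with A. Senger, arXiv:2203.00670.

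\bibitem{Cl} A. Clark, Homotopy commutativity and the Moore spectral sequence, \emph{Pacific J. Math.} \textbf{15} (1965), 65--74.

\bibitem{CLM} F.R. Cohen, T.J. Lada, and J.P. May, \emph{The Homology of Iterated Loop Spaces}, Lecture Notes in Math. \textbf{533}, Springer-Verlag, 1976.

\bibitem{El} B. Eldridge, Homotopy exponents of polyhedral products, arXiv:2605.08707.

\bibitem{FHT} Y. F\'elix, S. Halperin, and J.-C. Thomas, Exponential growth and an asymptotic formula for the ranks of homotopy groups of a finite 1-connected complex, \emph{Ann. of Math.} \textbf{170} (2009), 443--464.

\bibitem{HST} Y. Hao, Q. Sun, and S. Theriault, Moore's conjecture for polyhedral products, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{167} (2019), 23--33.

\bibitem{He} H.-W. Henn, On the growth of homotopy groups, \emph{Manuscripta Math.} \textbf{56} (1986), 235--245.

\bibitem{Hu} R. Huang, Local hyperbolicity, inert maps and Moore's conjecture, arXiv:2504.09787.

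\bibitem{HT} R. Huang and S. Theriault, Exponential growth in the rational homology of free loop spaces and in torsion homotopy groups, arXiv:2105.04426.

\bibitem{HW} R. Huang and J. Wu, Exponential growth of homotopy groups of suspended finite complexes, arXiv:1706.02918.

\bibitem{Ir} K. Iriye, On the ranks of homotopy groups of a space, \emph{Publ. Res. Inst. Math. Sci.} \textbf{23} (1987), 209--213.

\bibitem{IKL} K. Iriye, D. Kishimoto, and R. Levi, Characterisation of polyhedral products with finite generalised Postnikov decomposition, arXiv:2003.01842.

\bibitem{MN} C.A. McGibbon and J.A. Neisendorfer, On the homotopy groups of a finite dimensional space, \emph{Comment. Math. Helv.} \textbf{59} (1984), 253--257.

\bibitem{MW} C.A. McGibbon and C.W. Wilkerson, Loop spaces of finite complexes at large primes, \emph{Proc. Amer. Math. Soc.} \textbf{96} (1986), 698--702.

\bibitem{MM} J.W. Milnor and J.C. Moore, On the structure of Hopf algebras, \emph{Ann. of Math.} \textbf{81} (1965), 211--264.

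\bibitem{MS} J.C. Moore and L. Smith, Hopf algebras and multiplicative fibrations, I, \emph{Amer. J. Math.} \textbf{90} (1968), 752--780.

\bibitem{Sm} L. Smith, Homological algebra and the Eilenberg--Moore spectral sequence, \emph{Trans. Amer. Math. Soc.} \textbf{129} (1967), 58--93.

\end{thebibliography}

\end{document}
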